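\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{abstract}
We prove that in the ground state of the Lieb--Liniger Bose gas, at every
repulsive coupling and every density, an arc of length $\ell$ has entanglement
entropy $(\frac13+o(1))\log\ell$, as predicted by conformal field theory. For
Bethe states with $m$ Fermi seas the coefficient is $m/3$. Both results follow
from a uniform comparison of a Bethe state with the free fermion state that has
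the same quantum numbers.
\end{abstract}
\title[Entanglement entropy of the delta Bose gas]
{Entanglement entropy of the Bose gas\\ with repulsive delta-function interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Lieb and Liniger \cite{LL} diagonalized the delta Bose gas on the circle by the
Bethe ansatz. Apart from the centre of mass, their Hamiltonian is the Laplacian
on a Weyl alcove of type {\bf A} with a repulsive boundary condition. Yang and
Yang \cite{YY} solved the Bethe equations for all quantum numbers, Korepin
\cite{K82} established Gaudin's formula for the norms, and Dorlas \cite{Do}
showed that the eigenfunctions form an orthogonal basis. Emsiz \cite{E} extended
the completeness to all Weyl alcoves. The orthogonality and norm conjectures
stated in \cite{E} have recently been proved by van Diejen and Emsiz \cite{DE}.

These results settle the spectral theory for a fixed number $N$ of particles.
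The next question is what they imply when $N$ is large. A central prediction is
that the gas is then a conformal field theory of central charge one, and that
this number can be read off from the ground state: an arc of length $\ell$
should have entanglement entropy
\begin{equation}\label{e:law}
S\sim\tfrac13\log\ell ,
\end{equation}
whatever the coupling. The general law is due to Holzhey, Larsen and Wilczek
\cite{HLW} and to Calabrese and Cardy \cite{CC}. For the delta Bose gas it was
derived on physical grounds by Korepin \cite{K04}, and its R\'enyi version was
tested by Monte Carlo simulation in \cite{HRMD}. For free fermions, which
correspond to infinite coupling, the entropy is a function of a one-particle
operator and \eqref{e:law} is known \cite{JK,CMV,LSS}. At finite coupling there
is no such reduction. Cutting a Bethe function in two gives a sum of $2^N$
non-orthogonal product vectors \cite{IK}. This yields the bound $S\le N\log2$
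\cite{SV} and a way to compute entropies of individual states \cite{HJYZ}, but
we know of no published proof of \eqref{e:law} at any finite positive coupling.

In this paper we prove \eqref{e:law} for all repulsive couplings
(Theorem~\ref{law}). We deduce it from a statement about all Bethe states with
bounded rapidities (Theorem~\ref{comparison}): switching on the interaction
changes the entropy by little more than the square root of a free R\'enyi
entropy. The only deep facts about the model that we use are the norm formula on
the circle and the Plancherel formula on the line. The main observation is that
the logarithm of the Plancherel density is a convex function of the empirical
measure of the rapidities. Each of its tangents leads to a Slater determinant
that dominates a part of the Bethe state.

Section~\ref{s:main} contains the precise statements. In Section~\ref{s:slater}
we prove two inequalities for Slater determinants, and Section~\ref{s:free}
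treats infinite coupling. The domination is proved in Section~\ref{s:dom}. In
Section~\ref{s:proof} we cut the Bethe state into pieces to which it applies and
add up the resulting bounds.

\section{Entanglement}\label{s:main}
Let $c>0$ and consider $N$ bosons on a circle of length $L$ with Hamiltonian
$-\Delta+2c\sum_{j<k}\delta(x_j-x_k)$. We identify a symmetric function with its
restriction to $x_1<\dots<x_N$. Put $\theta(u)=2\arctan(u/c)$. For $\mu\in\R^n$
and $x_1<\dots<x_n$ the Bethe function is
\begin{equation}\label{e:bethe}
\phi_\mu(x)=\sum_{w\in\mathfrak S_n}\sgn(w)
\prod_{j<k}e^{i\theta(\mu_{wk}-\mu_{wj})/2}\prod_j e^{i\mu_{wj}x_j}.
\end{equation}
For all quantum numbers $n_1<\dots<n_N$ in $\mathbb L=\Z+\frac{N-1}2$ the Bethe
equations
\begin{equation}\label{e:BAE}
Z(\lambda_j)=2\pi n_j,\qquad Z(u)=Lu+\sum_{k=1}^N\theta(u-\lambda_k),
\end{equation}
have a unique real solution $\lambda_1<\dots<\lambda_N$. The corresponding
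$\phi_\lambda$ form a basis of eigenfunctions, and $n_j=j-\frac{N+1}2$ gives the
ground state \cite{LL,YY,Do}.

Let $D_j=Z'(\lambda_j)$, $D=\diag(D_j)$ and
$K=(\theta'(\lambda_j-\lambda_k))_{j,k}$. The Gaudin--Korepin formula
\cite{G,K82} reads
\begin{equation}\label{e:norm}
\int_{0<x_1<\dots<x_N<L}\abs{\phi_\lambda}^2dx=\det(D-K).
\end{equation}
The Plancherel formula on the line (\cite{G,HO}, see also \cite[Section 2]{PSp})
states that for square integrable $\varphi$ of bounded support in
$\{x_1<\dots<x_n\}$,
\begin{equation}\label{e:planch}
\norm\varphi^2=\int_{\R^n}\abs{\widehat\varphi(\mu)}^2\frac{d\mu}{n!(2\pi)^n},
\qquad \widehat\varphi(\mu)=\int\varphi(x)\phi_\mu(x)\,dx .
\end{equation}
We write $\Psi=\phi_\lambda/\norm{\phi_\lambda}$. The state with the same quantum
numbers at $c=\infty$ is $\Psi^\infty=L^{-N/2}\det(e^{2\pi in_jx_k/L})$.

The Fock space of an interval is
$\mathcal F(a,b)=\bigoplus_nL^2(a<x_1<\dots<x_n<b)$, and
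$\mathcal F(0,L)=\mathcal F(0,\ell)\otimes\mathcal F(\ell,L)$. For a vector $X$ in
a tensor product of two Hilbert spaces, $\norm X_p$ denotes the $\ell^p$-norm of
its Schmidt coefficients. This is the Schatten norm of $X$ viewed as an operator,
and we use the same notation for operators. For $p\ge1$ it is a norm, and it does
not increase under a tensor product of contractions. A unit vector $X$ with
reduced density matrix $\rho$ has the entropies
\[
S(X)=S_1(X)=-\Tr\rho\log\rho,\qquad S_\alpha(X)=\frac{\log\Tr\rho^\alpha}{1-\alpha}.
\]
They are nonincreasing in $\alpha$, and
\begin{equation}\label{e:renyi}
\log\norm X_p=\varepsilon S_{p/2}(X)\quad\text{if}\quad \frac1p=\frac12+\varepsilon .
\end{equation}

We fix $c>0$ and $\kappa\ge1$, and assume throughout that
\begin{equation}\label{e:standing}
\abs{n_j}\le\kappa L\quad(j=1,\dots,N),\qquad 3\le\ell\le L/2 .
\end{equation}
The letter $C$ denotes positive constants that depend only on $c$ and $\kappa$.
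In particular $N\le CL$. We put $s=\ell/L$.

The quantum numbers fall into maximal runs of consecutive elements of
$\mathbb L$, called Fermi seas. If there are $m$ of them, the Fermi points
$\nu_1<\dots<\nu_{2m}$ are the midpoints between an occupied element of
$\mathbb L$ and an unoccupied neighbour. The ground state has $m=1$ and
$\nu_2-\nu_1=N$.

\begin{thm}\label{law}
If there are $m$ Fermi seas and $\nu_{l+1}-\nu_l\ge L/\kappa$ for all $l$, then
\[
\abs{S(\Psi)-\frac m3\log\ell}\le C\sqrt{\log\ell}\,\log\log\ell .
\]
In particular this holds with $m=1$ for the ground state, whenever
$1/\kappa\le N/L\le\kappa$.
\end{thm}

The estimate is uniform in $L$. It therefore covers both the limit in which
$L\to\infty$ first and the limit at fixed $\ell/L$. States of the Bose gas with
several Fermi seas were studied in \cite{FEC}. The coefficient $m/3$ is familiar
from excited states of the XX chain, see \cite{AFC}, where the interacting XXZ
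chain is examined numerically.

\begin{thm}\label{comparison}
For arbitrary quantum numbers satisfying \eqref{e:standing}, put
$V=2+S_{1/2}(\Psi^\infty)$. Then
\[
\abs{S(\Psi)-S(\Psi^\infty)}\le C\sqrt V\log V .
\]
Moreover, the eigenvalues $t$ of the reduced density matrix of $\Psi$ with
$\abs{\log t+S(\Psi^\infty)}>C\sqrt V\log V$ have sum at most $e^{-\log^2V}$.
\end{thm}

We will see that $V\le C\min(\ell,m\log\ell)$ in all cases. For the ground state
the second assertion says that $\ell^{1/3+o(1)}$ Schmidt vectors are necessary
and sufficient to capture any fixed fraction, strictly between $0$ and $1$, of
the norm. Our estimates do not resolve the bounded terms in the formula of
\cite{CC}, and they do not determine $S_\alpha(\Psi)$ for fixed $\alpha\ne1$.

\section{Slater determinants}\label{s:slater}
For $I\subset\{1,\dots,N\}$ let $I'$ be the complement, $\one_I\in\R^N$ the
indicator vector and $\sgn(I)$ the sign of the shuffle $(I,I')$. A
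\emph{character} is a function $I\mapsto e^{i\omega\cdot\one_I}$ with
$\omega\in\R^N$. For a function $g$ of $I$, let $\norm g_\A$ be the infimum of the
total variations of the complex measures $\mathfrak m$ with
$g(I)=\int e^{i\omega\cdot\one_I}d\mathfrak m(\omega)$. This is a
submultiplicative norm on a finite dimensional algebra.

If $y$ is a real affine function of $\one_I$ and
$f(t)=\int e^{it\xi}\check f(\xi)d\xi$, then
\begin{equation}\label{e:wiener}
\norm{f\circ y}_\A\le\norm{\check f}_{L^1}\le C\norm f_{L^2}^{1/2}\norm{f'}_{L^2}^{1/2}.
\end{equation}
The second inequality follows from Cauchy--Schwarz. The indicator of
$\{I:\#I=n\}$ is an average of unimodular multiples of characters, so its norm is
at most $1$.

Let $0\le\Gamma\le1$ be an $N\times N$ matrix. Choose vectors
$\xi_1,\dots,\xi_N$ with Gram matrix $\Gamma$ and, in a second Hilbert space,
vectors $\xi'_1,\dots,\xi'_N$ with Gram matrix $1-\Gamma$. Write $\xi_I$ and
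$\xi'_I$ for the ordered wedge products and put
\[
\Phi_\Gamma[g]=\sum_Ig(I)\sgn(I)\,\xi_I\otimes\xi'_{I'} .
\]
Then $\Phi_\Gamma=\Phi_\Gamma[1]$ is the Slater determinant of the orthonormal
vectors $\xi_j\oplus\xi'_j$. Let
$h_\alpha(t)=(1-\alpha)^{-1}\log(t^\alpha+(1-t)^\alpha)$, and let $h_1$ be the limit
as $\alpha\to1$.

\begin{lem}\label{imag}
We have $S_\alpha(\Phi_\Gamma)=\Tr h_\alpha(\Gamma)$, and
$\norm{\Phi_\Gamma[g]}_p\le\norm g_\A\norm{\Phi_\Gamma}_p$ for $1\le p<\infty$.
\end{lem}

\begin{proof}
By the triangle inequality we may assume that $g$ is a character. The Schmidt
coefficients depend continuously on $\Gamma$, so we may also assume that
$1-\Gamma$ is invertible. Now $\Phi_\Gamma[g]$ is the wedge product of the vectors
$e^{i\omega_j}\xi_j\oplus\xi'_j$. Their components have Gram matrices
$W\Gamma W^*$ and $1-\Gamma$, with $W$ a diagonal unitary.

A linear change of basis makes the second components orthonormal and the first
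components orthogonal. The lengths of the latter are then the singular values
$\sigma_k$ of $\Gamma^{1/2}W^*(1-\Gamma)^{-1/2}$. Hence
\[
\norm{\Phi_\Gamma[g]}_p^p=\det(1-\Gamma)^{p/2}\prod_k(1+\sigma_k^p).
\]
Let $\gamma_k$ be the eigenvalues of $\Gamma$. By Horn's inequality for the
singular values of a product \cite{B}, $(\sigma_k)$ is log-majorized by
$(\sqrt{\gamma_k/(1-\gamma_k)})$. Since $\log(1+e^{pt})$ is convex and increasing,
the right-hand side is at most $\prod_k(\gamma_k^{p/2}+(1-\gamma_k)^{p/2})$, with
equality for $W=1$. Both claims follow.
\end{proof}

For $p=2$ the last step is Fiedler's determinant inequality \cite{F}. The next
lemma replaces the exponential Chebyshev inequality, which is not available
because the terms of $\Phi_\Gamma$ are not orthogonal. We identify $\psi\in\R^N$
with a diagonal matrix, and $\diag\Gamma$ is the vector of diagonal entries.

\begin{lem}\label{real}
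There is an absolute constant $\delta_0>0$ with the following property. Let
$\psi\in\R^N$ and $\delta=\max\abs{\psi_j}\le\delta_0$, and put
$\sigma=\delta\Tr\Gamma(1-\Gamma)+\norm{[\psi,\Gamma]}_1$. Then
\[
\norm{\Phi_\Gamma[g]}_2\le e^{C\delta\sigma}\,
\big\|g(I)\,e^{-\psi\cdot(\one_I-\diag\Gamma)}\big\|_\A .
\]
\end{lem}

\begin{proof}
By the definition of $\norm\cdot_\A$ it suffices to prove
$\norm{\Phi_\Gamma[g]}_2\le e^{\Tr\psi\Gamma+C\delta\sigma}$ for
$g(I)=e^{(\psi+i\omega)\cdot\one_I}$. In this case the squared norm is a Gram
determinant. It equals $\det(G+\Delta)$, where
\[
G=e^\psi\Gamma e^\psi+1-\Gamma,\qquad \Delta=\Gamma-W^*\Gamma W,
\]
and $W$ is a diagonal unitary. We take $\delta_0$ so small that
$\frac12\le G\le\frac32$.

Write $X\approx Y$ if $X-Y$ has operator norm at most $C\delta$ and trace norm at
most $C\sigma$. This implies $\norm{X-Y}_2^2\le C\delta\sigma$. Put
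$\beta_\pm=e^{\pm2\psi}-1$. Duhamel's formula gives $[e^{t\psi},\Gamma]\approx0$ for
$\abs t\le2$, and clearly $\beta_\pm\Gamma(1-\Gamma)\approx0$. Thus
$G\approx1+\beta_+\Gamma$. Since $\beta_++\beta_-=-\beta_+\beta_-$, we get
$G(1+\beta_-\Gamma)\approx1-\beta_+\beta_-\Gamma(1-\Gamma)\approx1$. Consequently
\begin{equation}\label{e:inverse}
G^{-1}\approx1+\beta_-\Gamma,\qquad
e^\psi\Gamma e^\psi G^{-1}\approx e^{2\psi}(1+\beta_-)\Gamma=\Gamma .
\end{equation}
The same holds with $t\psi$ in place of $\psi$, for $0\le t\le1$. For the
corresponding matrices $G_t$ we find
\[
\frac d{dt}\log\det G_t=2\re\Tr(\psi e^{t\psi}\Gamma e^{t\psi}G_t^{-1})
\le2\Tr\psi\Gamma+C\delta\sigma .
\]
As $G_0=1$, this gives $\log\det G\le2\Tr\psi\Gamma+C\delta\sigma$.

It remains to bound $\det(1+Y)$ for $Y=G^{-1/2}\Delta G^{-1/2}$. We have
$\Tr\Delta=0$. The matrices $(\Gamma-\Delta)^2$ and $\Gamma^2$ have the same
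diagonal, whence $2\re\Tr(\beta_-\Gamma\Delta)=\Tr(\beta_-\Delta^2)$. So
\eqref{e:inverse} yields
\[
\Tr Y=\Tr G^{-1}\Delta\le C\delta\norm\Delta_2^2+C\sqrt{\delta\sigma}\,\norm\Delta_2 .
\]
The spectrum of $Y$ lies in $[-1,2]$, where $\log(1+y)\le y-y^2/6$, and
$\norm Y_2\ge\frac23\norm\Delta_2$. Therefore
$\log\det(1+Y)\le\Tr Y-\frac2{27}\norm\Delta_2^2\le C\delta\sigma$ if $\delta_0$ is
small. All constants in this proof are absolute.
\end{proof}

\section{The impenetrable gas}\label{s:free}
Restricting the functions $L^{-1/2}e^{2\pi in_j(x-\ell/2)/L}$ to the two arcs, we
see that $\Psi^\infty=\Phi_{\Gamma^\infty}$ up to a phase, where
\[
\Gamma^\infty_{jk}=\frac{\sin\pi s(n_j-n_k)}{\pi(n_j-n_k)},\qquad \Gamma^\infty_{jj}=s .
\]
Since $h_{1/2}(t)=\log(1+2\sqrt{t(1-t)})$, the number $V$ is comparable to
$2+\Tr\sqrt{\Gamma^\infty(1-\Gamma^\infty)}$. The asymptotics in the next
proposition is known in various regimes \cite{JK,CMV,LSS}. We need it uniformly in
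$\ell/L$, so we include a proof. The reduction to the kernel $1/(t+t')$ follows
the idea of Landau and Widom \cite{LW}.

\begin{prop}\label{free}
If there are $m$ Fermi seas, then $V\le C\min(\ell,m\log\ell)$. Under the
hypothesis of Theorem~\ref{law},
$\abs{S(\Psi^\infty)-\frac m3\log\ell}\le C\sqrt{\log\ell}$.
\end{prop}

\begin{proof}
The number $\Tr\sqrt{\Gamma^\infty}$ is the trace norm of the map
$\mathbb C^N\to L^2(0,\ell)$ with kernel $L^{-1/2}e^{2\pi in_jx/L}$. On an interval
of length at most one, Taylor expansion in $x$ bounds this norm by
$e^{2\pi\kappa}\sqrt{N/L}$. Hence $V\le C\ell$.

On $\ell^2(\mathbb L)$ let $\Pi$ be the orthogonal projection with matrix
$\sin\pi s(n-n')/\pi(n-n')$, and let $E$ be the projection onto the occupied
sites. The nonzero singular values of $X=[E,\Pi]$ are those of
$\sqrt{\Gamma^\infty(1-\Gamma^\infty)}$, each taken twice. For $t>0$,
$1\le l\le2m$ and $a,b\in\{\pm1\}$ define the vector $e_t^{l,a,b}$ by
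\[
e^{l,a,b}_t(n)=e^{-t\abs{n-\nu_l}+ib\pi sn}\ \text{ if }a(n-\nu_l)>0,
\qquad e^{l,a,b}_t(n)=0\ \text{ otherwise}.
\]
Its squared norm is $1/(2\sinh t)$. From $E=\sum_l(-1)^{l+1}1_{\{n>\nu_l\}}$ and
$1/\abs{n-n'}=\int_0^\infty e^{-t\abs{n-n'}}dt$ we obtain
\[
X=\int_0^\infty X_t\,dt,\qquad
X_t=\frac1{2\pi i}\sum_{l,a,b}(-1)^{l+1}b\;e_t^{l,a,b}\,(e_t^{l,-a,b})^* .
\]
We use three bounds on $X_t$. First, $\norm{X_t}_1\le Cm/t$. Second,
$e^{-ib\pi s\nu_l}e_t^{l,a,b}$ lies within $Cst^{-3/2}$ of a vector that does not
depend on $b$, so summing over $b$ gives $\norm{X_t}_1\le Cms/t^2$. Third, for
$t\le1/L$ we have $\norm{e_t^{l,a,b}-e_t^{l+1,a,b}}^2\le CL$, so summing over $l$
gives $\norm{X_t}_1\le Cm\sqrt{L/t}$. Thus $X'=\int_{1/L}^sX_tdt$ satisfies
\[
\norm{X-X'}_1\le Cm,\qquad \norm{X'}_1\le Cm\log\ell .
\]
This proves $V\le Cm\log\ell$.

Now assume $\nu_{l+1}-\nu_l\ge L/\kappa$, so that $m\le C$. Define
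$U:L^2(1/L,s)^{8m}\to\ell^2(\mathbb L)$ by
$Uf=\sum_{l,a,b}\int f_{l,a,b}(t)e_t^{l,a,b}dt$. Then $X'=U\Omega U^*/2\pi$ with
$\Omega$ a constant unitary matrix of size $8m$. Let $H$ be the direct sum of $8m$
copies of the operator with kernel $1/(t+t')$. We claim that
$\norm{U^*U-H}_1\le C$, and we check this block by block.

A block of $U^*U$ with $l\ne l'$ is a sum over $n$ of operators of rank at most
one. Its trace norm is at most
\[
\sum_n\frac{e^{-(\abs{n-\nu_l}+\abs{n-\nu_{l'}})/L}}
{2\sqrt{\abs{n-\nu_l}\abs{n-\nu_{l'}}}}\le C .
\]
The blocks with $l=l'$ and $a\ne a'$ vanish. Up to a constant phase, each
remaining block of $U^*U-H$ has kernel $F(t+t')$, where
\[
F(z)=\frac1{2\sinh(z/2)}-\frac1z\qquad\text{or}\qquad
F(z)=\frac1{2\sinh(z/2\pm i\pi s)} .
\]
These functions are holomorphic and bounded by $C/s$ for $\abs z\le3s$. The kernel
$(t+t')^k$ has trace norm at most $s(2s)^k$. Taylor expansion of $F$ now proves
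the claim.

The Powers--St{\o}rmer inequality \cite{PS} gives
$\norm{\,\abs U-H^{1/2}}_2^2\le\norm{U^*U-H}_1\le C$. Also $\Tr H=4m\log\ell$, and
$\Omega$ commutes with $H$. Hence
$\norm{\,\abs U\Omega\abs U-\Omega H}_1\le C\sqrt{\log\ell}$. The operators
$\abs U\Omega\abs U$ and $U\Omega U^*$ have the same nonzero singular values. By
Mirsky's inequality \cite{B}, the singular values of $X$ and of $H/2\pi$ therefore
differ by at most $C\sqrt{\log\ell}$ in $\ell^1$.

Define $\tilde h$ on $[0,\frac12]$ by $\tilde h(\sqrt{t(1-t)})=h_1(t)$, and extend
it by a constant. Its derivative at $1/(2\cosh u)$ is $2u/\sinh u$, so it is
Lipschitz. After the substitution $t=e^x/L$ we obtain
\[
S(\Psi^\infty)=4m\Tr\tilde h(\mathcal K)+O(\sqrt d),\qquad d=\log\ell,
\]
where $\mathcal K$ acts on $L^2(0,d)$ with kernel $k(x-y)$, and
$k(x)=1/(4\pi\cosh(x/2))$.

For $z\ge0$ the kernel $k(x+y+z)$ on $(0,\infty)^2$ has trace norm $O(e^{-z/2})$.
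Indeed, in the variables $u=e^{-x}$, $v=e^{-y}$ it becomes the smooth kernel
$e^{-z/2}/(2\pi(1+e^{-z}uv))$ on the unit square. So replacing $k$ by its
$d$-periodization changes $\mathcal K$ by $O(1)$ in trace norm. The periodized
operator has the eigenvalues $1/(2\cosh(2\pi^2j/d))$, $j\in\Z$. Comparing a sum
with an integral we find
\[
\Tr\tilde h(\mathcal K)=\frac d{4\pi^2}\int_\R h_1\Big(\frac1{1+e^u}\Big)du+O(1)
=\frac d{12}+O(1).\qedhere
\]
\end{proof}

\section{Domination}\label{s:dom}
We return to finite $c$. Sort the permutations in \eqref{e:bethe} by the set $I$ of
rapidities assigned to the particles in $(0,\ell)$. This gives the splitting
formula (cf.\ \cite{IK,SV}) $\Psi=\Psi[1]$, where
\begin{equation}\label{e:split}
\Psi[g]=\det(D-K)^{-1/2}\sum_Ig(I)\sgn(I)
\prod_{j\in I,\,k\in I'}e^{i\theta(\lambda_k-\lambda_j)/2}\;
\phi_{\lambda_I}\otimes\phi_{\lambda_{I'}} .
\end{equation}
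Here $\lambda_I=(\lambda_j)_{j\in I}$, and the two factors are restricted to
$(0,\ell)$ and $(\ell,L)$. As $\theta$ is odd, we may let $k$ run over all indices
in the product. The product is therefore a character of $I$.

The matrix $P=D^{-1}K$ has positive entries and row sums $1-L/D_j\le1-1/C$. Its
eigenvalues are nonnegative because $K$ is positive semidefinite, and
$\Tr P\le C$. Hence
\begin{equation}\label{e:P}
\norm{(1-P)^{-1}}_{\ell^\infty\to\ell^\infty}\le C,\qquad \det(1-P)\ge1/C .
\end{equation}

For a finitely supported real measure $x$ of total mass zero put
\begin{equation}\label{e:Q}
Q(x)=-\iint\log\Big(1+\frac{(u-v)^2}{c^2}\Big)dx(u)\,dx(v)
=\int_\R\Big|\int e^{itu}dx(u)\Big|^2\frac{e^{-c\abs t}}{\abs t}\,dt\ge0 .
\end{equation}
The second equality follows from
$\log(1+u^2/c^2)=\int_\R(1-\cos tu)e^{-c\abs t}dt/\abs t$. We regard a vector
$x\in\R^N$ as the measure $\sum_jx_j\delta_{\lambda_j}$.

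To each $J\subset\{1,\dots,N\}$ we attach the function
$Z_J(u)=\ell u+\sum_{j\in J}\theta(u-\lambda_j)$ and the matrix
\[
\Gamma^J_{jk}=\frac{2\sin\frac12(Z_J(\lambda_j)-Z_J(\lambda_k))}
{(\lambda_j-\lambda_k)\sqrt{D_jD_k}},\qquad
\Gamma^J_{jj}=\frac{Z_J'(\lambda_j)}{D_j}.
\]

\begin{prop}\label{dom}
We have $0\le\Gamma^J\le1$. There is a character $\chi$, depending on $J$, such
that for all $p\ge1$ and all $g$ supported on $\{I:\#I=\#J\}$,
\[
\norm{\Psi[g]}_p\le C\,\big\|\Phi_{\Gamma^J}\big[\chi\,g\,e^{Q(\one_I-\one_J)/2}\big]\big\|_p .
\]
\end{prop}

\begin{proof}
Let $n=\#J$ and $f(u)=1+iu/c$, so that $f/\abs f=e^{i\theta/2}$ on $\R$. For
$\mu\in\R^n$ put $\varpi(\mu)=\prod_{j<k}\abs{f(\mu_k-\mu_j)}$, and let
$B(u)=\prod_{j\in J}f(\lambda_j-u)$. For $\varphi\in L^2(0<x_1<\dots<x_n<\ell)$
define the antisymmetric function
\[
G_\varphi(\mu)=\frac{\varpi(\lambda_J)\,\varpi(\mu)}{B(\mu_1)\cdots B(\mu_n)}\,
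\widehat\varphi(\mu).
\]
By the definition of $Q$, the fraction has modulus
\begin{equation}\label{e:modulus}
\exp\Big(-\tfrac14Q\big(\textstyle\sum_{k=1}^n\delta_{\mu_k}-\sum_{j\in J}\delta_{\lambda_j}\big)\Big)\le1 .
\end{equation}
By \eqref{e:planch}, $\varphi\mapsto G_\varphi$ is thus a contraction into
$\bigwedge^nL^2(\R,du/2\pi)$, which we realize as the antisymmetric functions with
the measure $d\mu/(n!(2\pi)^n)$.

The zeros of $B$ lie in the lower half-plane, and
$\Theta=e^{iZ_J}=e^{i\ell u}\,\overline{B(\bar u)}/B(u)$ is an inner function of
the upper half-plane that is analytic near $\R$. Fix real values for all variables
but one, which we call $u$. By \eqref{e:bethe}, $\varpi\widehat\varphi$ has the form
\[
\sum_{k=0}^{n-1}u^k\int_0^\ell\varphi_k(x)e^{iux}dx,\qquad\varphi_k\in L^2(0,\ell).
\]
As $\deg B=n$, the function $G_\varphi$ of $u$ lies in the Hardy space $H^2$ of the
upper half-plane, and $\overline\Theta G_\varphi$ lies in that of the lower
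half-plane. In other words $G_\varphi\in H^2\ominus\Theta H^2$. At a real point $v$
the reproducing kernel of this space, for the measure $du/2\pi$, is
\[
k_v(u)=\frac{\Theta(u)\overline{\Theta(v)}-1}{i(u-v)} .
\]
Put $\zeta_j=\overline{k_{\lambda_j}}$. Using the reproducing property in each
variable, and then antisymmetry, we get for $\#I=n$
\[
G_\varphi(\lambda_I)=\int G_\varphi(\mu)\,
\det\big(\zeta_j(\mu_k)\big)_{j\in I,\,k\le n}\frac{d\mu}{n!(2\pi)^n}.
\]
Let $T$ be the transpose of the contraction $\varphi\mapsto G_\varphi$. Since
$\varphi$ is arbitrary, the last identity and \eqref{e:modulus} say that in
$\mathcal F(0,\ell)$
\begin{equation}\label{e:left}
\phi_{\lambda_I}=e^{Q(\one_I-\one_J)/4}\prod_{j\in I}\frac{B(\lambda_j)}{\abs{B(\lambda_j)}}\;T\zeta_I .
\end{equation}
For $n=0$ this is trivial. The inner product of $k_v$ and $k_u$ is $k_v(u)$. So
after multiplying the vectors $D_j^{-1/2}\zeta_j$ by suitable phases we obtain
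vectors $\xi_j$ with Gram matrix $\Gamma^J$.

We treat the arc $(\ell,L)$ in the same way, with $J'$ in place of $J$ and
$L-\ell$ in place of $\ell$. Translating this arc to $(0,L-\ell)$ multiplies
$\phi_{\lambda_{I'}}$ by $\prod_{j\in I'}e^{i\lambda_j\ell}$. The exponential factor
in \eqref{e:left} is unchanged, because $\one_{I'}-\one_{J'}=\one_J-\one_I$. The
function $Z_J$ is replaced by $Z-Z_J$. By the Bethe equations \eqref{e:BAE}, the
resulting Gram matrix has diagonal entries $1-\Gamma^J_{jj}$ and off-diagonal
entries $-(-1)^{n_j-n_k}\Gamma^J_{jk}$. After a change of signs we thus have vectors
$\xi'_j$ with Gram matrix $1-\Gamma^J$. In particular $0\le\Gamma^J\le1$.

Insert \eqref{e:left} and its counterpart, with contraction $T'$, into
\eqref{e:split}. The phases combine into a character $\chi$ times a constant. Up to
this constant phase,
\[
\Psi[g]=\det(1-P)^{-1/2}\,(T\otimes T')\,\Phi_{\Gamma^J}\big[\chi\,g\,e^{Q(\one_I-\one_J)/2}\big].
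\]
Now use \eqref{e:P}.
\end{proof}

The fact that the two Gram matrices add up to the identity is an instance of the
orthogonality of Clark's bases \cite{Cl}, here for the inner function $e^{iZ}$.

\section{Proof of the entropy formula}\label{s:proof}
Proposition~\ref{dom} is useful when $Q(\one_I-\one_J)$ is bounded on the support
of $g$. We first introduce coordinates in which this can be arranged.

The Bethe equations for $j=1$ and $j=N$ show that $\abs{\lambda_j}\le q:=2\pi\kappa$
for all $j$. Fix $r>1$, depending only on $c$ and $\kappa$, such that the closed
solid ellipse $\E$ with foci $\pm q$ and sum of semi-axes $qr^3$ lies in
$\abs{\im u}\le c/4$. Let $t_k(u)=T_k(u/q)$, with $T_k$ the Chebyshev polynomial. By
Bernstein's classical estimate, a function $F$ holomorphic on $\E$ has an
expansion $\sum_kb_kt_k$ with $\abs{b_k}\le2r^{-3k}\sup_\E\abs F$. For $x\in\R^N$ and
$k\ge0$ put
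\[
\eta_k(x)=r^{-2k}\sum_jt_k(\lambda_j)\big((1-P)x\big)_j,\qquad
y_k(I)=\eta_k(\one_I-s\one),
\]
where $\one=(1,\dots,1)$. Note that $(1-P)s\one=\ell D^{-1}\one$ and
$\diag\Gamma^J=\ell D^{-1}\one+P\one_J$. Therefore
\begin{equation}\label{e:mean}
\one_I-\diag\Gamma^J=(1-P)(\one_I-s\one)+P(\one_I-\one_J).
\end{equation}
The next lemma is a finite version of the usual dressing operation of the Bethe
ansatz.

\begin{lem}\label{dress}
If $F$ is holomorphic on $\E$, then $\sum_jF(\lambda_j)x_j=\sum_kF_k\eta_k(x)$ for
all $x\in\R^N$, with $\abs{F_k}\le Cr^{-k}\sup_\E\abs F$. If $\sum_jx_j=0$, then
$Q(x)=\sum_{k,l}Q_{kl}\eta_k(x)\eta_l(x)$ with $\abs{Q_{kl}}\le Cr^{-k-l}$. The
coefficients do not depend on $x$.
\end{lem}

\begin{proof}
Let $z=(1-P)x$. Then $x=z+(1-P)^{-1}Pz$, so
$\sum_jF(\lambda_j)x_j=\sum_j\tilde F(\lambda_j)z_j$ with
\[
\tilde F(u)=F(u)+\sum_{j,l}F(\lambda_j)\big((1-P)^{-1}\big)_{jl}D_l^{-1}\theta'(\lambda_l-u).
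\]
By \eqref{e:P}, $D_l\ge L$ and $N\le CL$, we have
$\sup_\E|\tilde F|\le C\sup_\E\abs F$. Expanding $\tilde F$ in the $t_k$ gives the
first claim. The $F_k$ are bounded linear functionals of $F$, and the kernel in
\eqref{e:Q} is holomorphic and bounded on $\E\times\E$. So the second claim follows
by applying the first in each variable.
\end{proof}

\begin{lem}\label{perturb}
Let $R(J)=1+\sum_kr^{-k}\abs{y_k(J)}$. For absolutely continuous $h$ on $[0,1]$,
\[
\abs{\Tr h(\Gamma^J)-\Tr h(\Gamma^\infty)}\le C\norm{h'}_{L^2}R(J).
\]
Moreover $\norm{[t_k(\lambda),\Gamma^J]}_1\le Ck^2$, where $\lambda$ is viewed as a
diagonal matrix.
\end{lem}

\begin{proof}
Write $R=R(J)$ and $Z_J=sZ+z$, where
$z(u)=\sum_j(\one_J-s\one)_j\,\theta(u-\lambda_j)$. Lemma~\ref{dress} gives
$\abs z\le CR$ on $\E$. Since $\theta'(u)=(c+iu)^{-1}+(c-iu)^{-1}$, we have
$\re Z'\ge L$ on $\E$. By convexity of $\E$, $\abs{Z(u)-Z(v)}\ge L\abs{u-v}$ there.
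For $u\in[-q,q]$ the function
\[
M(u,v)=\frac{e^{i(z(u)-z(v))/2}}{(u-v)\sqrt{Z'(u)}\sqrt{Z'(v)}}-\frac1{Z(u)-Z(v)}
\]
is holomorphic in $v\in\E$, because the poles at $v=u$ cancel. It is bounded by
$e^{CR}/L$ on the boundary of $\E$, and hence on $\E$. By \eqref{e:BAE},
\[
\Gamma^J_{jk}-\Gamma^\infty_{jk}=2\im\big(e^{i\pi s(n_j-n_k)}M(\lambda_j,\lambda_k)\big).
\]
This includes $j=k$, where $2\im M(u,u)=z'(u)/Z'(u)$.

Keep the first $l$ terms of the Chebyshev expansion of $M$ in $v$. This
approximates $\Gamma^J-\Gamma^\infty$ by a matrix of rank at most $2l$, with an error
of at most $e^{CR}r^{-3l}/L$ in each entry. As $N\le CL$, the singular values of
$\Gamma^J-\Gamma^\infty$ satisfy $\sigma_k\le e^{CR}r^{-k}$.

Extend $h$ by constants to $\R$. Pass from $\Gamma^\infty$ to $\Gamma^J$ by adding the
rank one terms of the spectral decomposition of the difference one at a time. By
interlacing, in the $k$th step the eigenvalues sweep out non-overlapping intervals
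of total length $\sigma_k$. By Cauchy--Schwarz the trace of $h$ changes by at most
$\norm{h'}_{L^2}\min(1,\sigma_k^{1/2})$. Summing over $k$ gives the first claim.

Put $Y_k=[t_k(\lambda),\Gamma^J]$. By the formula for $\Gamma^J$, the matrix $qY_1$ is
a sum of two rank one matrices of norm at most $N/L$. The Chebyshev recursion
gives
\[
Y_k=U_{k-1}(\lambda/q)Y_1+2\sum_{l=1}^{k-1}U_{k-1-l}(\lambda/q)\,Y_1\,t_l(\lambda),
\]
where the Chebyshev polynomials of the second kind satisfy $\abs{U_l}\le l+1$ on
$[-1,1]$. This gives the second claim.
\end{proof}

We can now prove the main estimate. It holds for both signs of $\varepsilon$, which
is why an upper bound on norms bounds the entropy from both sides.

\begin{prop}\label{key}
There is $\varepsilon_0\in(0,1/20]$, depending only on $c$ and $\kappa$, such that
for $0<\abs\varepsilon\le\varepsilon_0$ and $1/p=1/2+\varepsilon$,
\[
\log\norm\Psi_p\le\varepsilon S(\Psi^\infty)+C\varepsilon^2V+C\log^2\abs\varepsilon .
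\]
\end{prop}

\begin{proof}
\emph{Step 1: a partition of unity.} Let $\Lambda(t)=\max(1-\abs t,0)$. For a finitely
supported sequence of integers $a=(a_k)_{k\ge0}$ put
\[
w_a(I)=\prod_{k\ge0}\Lambda(y_k(I)-a_k),\qquad R_a=1+\sum_kr^{-k}\abs{a_k}.
\]
The integer translates of $\Lambda$ sum to one, and $\sum_k\abs{y_k(I)}<\infty$. Hence
$\sum_aw_a=1$. Each factor of $w_a$ has $\A$-norm at most $1$, because $\Lambda$ is
positive definite and $\Lambda(0)=1$. Let $g_{a,n}$ be the product of $w_a$ and the
indicator of $\{\#I=n\}$. Then $\norm{g_{a,n}}_\A\le1$ and
\begin{equation}\label{e:sum}
\Psi=\sum_{a,n}\Psi[g_{a,n}].
\end{equation}
If $I$ and $J$ lie in the support of $w_a$, then $\abs{\eta_k(\one_I-\one_J)}<2$ for
all $k$. Lemma~\ref{dress} with $F=1$ gives $\abs{\#I-\#J}\le C$. So for each $a$ at
most $C$ of the functions $g_{a,n}$ are nonzero.

Fix a nonzero $g=g_{a,n}$ and a set $J$ in its support. Then $R(J)\le CR_a$. We
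claim that if $F$ is holomorphic on $\E$ with $\abs F\le C$, then
\begin{equation}\label{e:tame}
I\mapsto\exp\Big(\tfrac12Q(\one_I-\one_J)-\sum_jF(\lambda_j)(\one_I-\one_J)_j\Big)
\end{equation}
agrees on the support of $g$ with a function of $\A$-norm at most $C$. To see this,
expand the exponent by Lemma~\ref{dress}. Then replace each $\eta_k(\one_I-\one_J)$
by $f(\eta_k(\one_I-\one_J))$, where $f\in C_c^\infty(\R)$ is a fixed function with
$f(t)=t$ on $[-2,2]$. This changes nothing on the support of $g$. By
\eqref{e:wiener} the new exponent has $\A$-norm at most $C$, and the claim follows
by submultiplicativity.

\emph{Step 2: the entanglement of one piece.} Let $1/\tilde p=1/2+2\varepsilon$ and
$\alpha=\tilde p/2\in[\frac56,\frac54]$. For $\alpha$ in this range, direct
differentiation gives
\[
\abs{h_\alpha'(t)}\le C(t(1-t))^{-1/3},\qquad
\abs{h_\alpha(t)-h_1(t)}\le C\abs{\alpha-1}\sqrt{t(1-t)} .
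\]
By Lemma~\ref{perturb} it follows that
$|\Tr h_\alpha(\Gamma^J)-S(\Psi^\infty)|\le CR_a+C\abs\varepsilon V$. We combine this
with Proposition~\ref{dom}, Lemma~\ref{imag}, \eqref{e:renyi} and \eqref{e:tame} for
$F=0$, and obtain
\begin{equation}\label{e:pbound}
\norm{\Psi[g]}_{\tilde p}\le C\norm{\Phi_{\Gamma^J}}_{\tilde p}\le
C\exp\big(2\varepsilon S(\Psi^\infty)+C\varepsilon^2V+C\abs\varepsilon R_a\big).
\end{equation}

\emph{Step 3: the size of one piece.} Let $\delta>0$ be small, put
$\tau_k=\delta r^k$, and define
\[
\psi_j=\delta\sum_{k:\,a_k\ne0}\sgn(a_k)\,r^{-k}t_k(\lambda_j).
\]
Then $\max\abs{\psi_j}\le C\delta\le\delta_0$. Lemma~\ref{perturb} gives
$\norm{[\psi,\Gamma^J]}_1\le C\delta$ and $\Tr\Gamma^J(1-\Gamma^J)\le C(V+R_a)$. By
\eqref{e:mean},
\[
\psi\cdot(\one_I-\diag\Gamma^J)=\sum_{k:\,a_k\ne0}\sgn(a_k)\tau_k\,y_k(I)
+\sum_jF(\lambda_j)(\one_I-\one_J)_j ,
\]
where $F(u)=\sum_l\psi_lD_l^{-1}\theta'(\lambda_l-u)$ is bounded by $C$ on $\E$. The
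second sum is covered by \eqref{e:tame}.

For the first sum, consider $\Lambda(t-1)e^{-\tau t}$ with $\tau\ge0$. This function
has $L^2$-norm at most $C(1+\tau)^{-3/2}$, and its derivative has $L^2$-norm at most
$C(1+\tau)^{-1/2}$. By translation, reflection and \eqref{e:wiener} we get, for
$a_k\ne0$,
\[
\big\|\Lambda(y_k-a_k)e^{-\sgn(a_k)\tau_ky_k}\big\|_\A\le
\frac{C}{1+\tau_k}\,e^{-\tau_k(\abs{a_k}-1)} .
\]
The factors with $a_k=0$ still have norm at most $1$. Proposition~\ref{dom} and
Lemma~\ref{real} now yield
\begin{equation}\label{e:2bound}
\norm{\Psi[g]}_2\le Ce^{C\delta^2(V+R_a)}
\prod_{k:\,a_k\ne0}\frac{C}{1+\tau_k}\,e^{-\tau_k(\abs{a_k}-1)} .
\end{equation}

\emph{Step 4: summation.} H\"older's inequality gives
$\norm X_p\le\norm X_2^{1/2}\norm X_{\tilde p}^{1/2}$. In the geometric mean of
\eqref{e:pbound} and \eqref{e:2bound}, the coefficient of $R_a$ in the exponent is at
most $C_1(\abs\varepsilon+\delta^2)$, with $C_1\ge1$ independent of $\varepsilon$ and
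$\delta$. Choose $\delta=8C_1\abs\varepsilon$. Take $\varepsilon_0$ so small that
$\delta\le1/(8C_1)$ and Step~3 applies. The coefficient is then at most $\delta/4$.

We use $R_a\le1+\sum_k\abs{a_k}$ and apply the triangle inequality to \eqref{e:sum}.
The sum over $a$ factorizes, and we get
\[
\norm\Psi_p\le Ce^{\varepsilon S(\Psi^\infty)+C\varepsilon^2V}
\prod_{k\ge0}\Big(1+\frac C{\sqrt{1+\tau_k}}\sum_{b\ge1}e^{-\tau_k(b-1)/2+\delta b/4}\Big).
\]
Since $\delta\le\min(1,\tau_k)$, the sum over $b$ is at most $C(1+1/\tau_k)$. There are
at most $C\log(1/\delta)$ factors with $\tau_k\le1$, and each is at most $C/\delta$.
The other factors are at most $1+C\tau_k^{-1/2}$, so their product is at most $C$.
The whole product is therefore at most $\exp(C\log^2\abs\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{comparison}]
If $\varepsilon>0$ then $p/2<1$, and if $\varepsilon<0$ then $p/2>1$. In both cases the
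monotonicity of $S_\alpha$ and \eqref{e:renyi} give
$\varepsilon S(\Psi)\le\log\norm\Psi_p$. Apply Proposition~\ref{key} with
$\varepsilon=\pm\varepsilon_0V^{-1/2}\log V$. This is allowed because
$0<V^{-1/2}\log V\le1$. We obtain
\[
\varepsilon\big(S(\Psi)-S(\Psi^\infty)\big)\le
\log\norm\Psi_p-\varepsilon S(\Psi^\infty)\le C\log^2V
\]
for both signs, which proves the first assertion.

Let $t$ run over the nonzero eigenvalues of the reduced density matrix of $\Psi$.
As $1-p/2=p\varepsilon$, the second inequality above can be written as
\[
\sum_tt\,e^{-p\varepsilon(\log t+S(\Psi^\infty))}\le e^{C\log^2V}.
\]
Markov's inequality, applied for both signs of $\varepsilon$, proves the second
assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{law}]
Here $m\le C$. Proposition~\ref{free} gives $V\le C\log\ell$ and
$S(\Psi^\infty)=\frac m3\log\ell+O(\sqrt{\log\ell})$. The result now follows from
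Theorem~\ref{comparison}.
\end{proof}

\end{document}
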